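\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Hameo}{Hameo}
\DeclareMathOperator{\FHomeo}{FHomeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{Eggbeater maps and torsion in the abelianization\\ of the group of area-preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
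\maketitle

\begin{abstract}
The group $G$ of area-preserving homeomorphisms of the sphere, or of the disc, is not simple, and all of its proper quotients factor through its abelianization. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith asked whether the isomorphism between $\R$ and the abelianization of the smooth group of the disc has a counterpart for $G$. We show that the abelianization of $G$ is not isomorphic to $\R$: it contains a continuum of elements of order two. More precisely, we construct a homeomorphism of infinite Hofer energy whose square is a product of two commutators. It is an infinite product of eggbeater maps. The proof combines link Floer homology with a group-theoretic lemma on words of a free group placed inside the mapping class group of a sphere with many marked points.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

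Let $G$ be the group of area- and orientation-preserving homeomorphisms of the two-sphere, or the group of area-preserving homeomorphisms of the disc which are the identity near the boundary. Fathi~\cite{F} asked whether these groups are simple. They are not: this was proved for the disc in~\cite{CHS1}, and for the sphere in~\cite{CHS2} and~\cite{PS23}. Every non-trivial normal subgroup of $G$ contains $[G,G]$ (see~\cite[\S2.2]{CHMSS1}). Describing the normal subgroups of $G$ therefore amounts to describing the abelian group $G/[G,G]$.

For compactly supported area-preserving diffeomorphisms of the disc, the abelianization is $\R$, by a theorem of Banyaga~\cite{Ban}. In~\cite[\S1.6]{CHMSS2}, Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith ask whether this has a counterpart for homeomorphisms. They record what is known: $G/[G,G]$ contains a copy of $\R$ and has the cardinality of $\R$. The quotient of $G$ by the subgroup of hameomorphisms is in the same situation~\cite[\S1.2]{CHMSS1}. The homomorphisms on $G$ constructed in these works come from real-valued spectral invariants, and cannot detect torsion.

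In this paper we show that all these quotients have torsion, and so none of them is isomorphic to $\R$.

We use the method by which Polterovich and Shelukhin~\cite{PS16} and Chor~\cite{Ch} found Hamiltonian diffeomorphisms far from being powers. Two shears along crossing annuli turn a word in a free group into a diffeomorphism, called an eggbeater map. Floer homology recovers the word from homotopy classes of trajectories. What remains, and this is the point of~\cite{Ch}, is an algebraic problem: one has to show that the relevant property of the word survives when the free group is mapped into a larger group. In~\cite{Ch} the property is non-conjugacy and the larger group is a surface group. For us the property is that of having large commutator length and a square of small commutator length, and the larger group is the mapping class group of a sphere with marked points (Lemma~\ref{lem:main}).

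\subsection{Preliminaries}

Let $\Sigma$ be a compact connected surface of genus zero, with or without boundary, and let $\omega$ be an area form on it. Hamiltonians $H:[0,1]\times\Sigma\to\R$ are smooth and vanish near $\partial\Sigma$. Their time-one maps $\phi_H^1$ form the group $\Ham(\Sigma)$. Put
\[
\|H\|=\int_0^1\big(\max H_t-\min H_t\big)\,dt,\qquad
\|\psi\|=\inf\{\|H\| : \phi^1_H=\psi\}.
\]
The second quantity is Hofer's norm. Let $G(\Sigma)$ be the group of homeomorphisms which are the identity near $\partial\Sigma$ and are uniform limits of elements of $\Ham(\Sigma)$. For the sphere and the disc this is the group $G$ above.

\begin{definition}
An element of $G(\Sigma)$ has \emph{finite energy} if it is the uniform limit of a sequence $\psi_n\in\Ham(\Sigma)$ with $\sup_n\|\psi_n\|<\infty$. The set of such elements is denoted $\FHomeo(\Sigma)$.
\end{definition}

If one asks instead that the Hamiltonians of the $\psi_n$ form a Cauchy sequence, one obtains the group $\Hameo(\Sigma)$ of hameomorphisms, which goes back to Oh and M\"uller~\cite{OM}. By~\cite[Proposition 2.2]{CHMSS1}, both sets are normal subgroups of $G(\Sigma)$, and
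\begin{equation}\label{eq:incl}
[G(\Sigma),G(\Sigma)]\subset\Hameo(\Sigma)\subset\FHomeo(\Sigma).
\end{equation}
Our convention for commutators is $[f,g]=fgf^{-1}g^{-1}$.

\subsection{Results}

\begin{theorem}\label{thm:root}
Let $\Sigma$ be a compact connected surface of genus zero with an area form, and let $p$ be an interior point. There exist $z,f_1,g_1,f_2,g_2\in G(\Sigma)$, smooth away from $p$ and supported in any prescribed neighbourhood of $p$, such that
\[
z^2=[f_1,g_1][f_2,g_2]\qquad\text{and}\qquad z\notin\FHomeo(\Sigma).
\]
\end{theorem}

\begin{theorem}\label{thm:torsion}
Let $\Sigma$ be as above and let $G=G(\Sigma)$. Each of the abelian groups
\[
G/[G,G],\qquad G/\Hameo(\Sigma),\qquad G/\FHomeo(\Sigma)
\]
contains a $\Z/2$-vector space of dimension $2^{\aleph_0}$. In particular, none of them is isomorphic to $\R$.
\end{theorem}

Thus a square root of a hameomorphism can have infinite energy. Moreover, $z$ is killed by every homomorphism from $G$ to a torsion-free abelian group. So none of the subgroups in~\eqref{eq:incl} can be characterized as the common kernel of real-valued homomorphisms.

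There is also a consequence for diffeomorphisms. McDuff~\cite{McD} proved that the group of all volume-preserving diffeomorphisms of $\R^n$ is perfect for $n\geq3$. For $n=2$ and finite total area it is not perfect~\cite{CHS2}.

\begin{corollary}\label{cor:plane}
Let $\Omega$ be an area form on $\R^2$ of finite total area. The abelianization of the group $\Diff(\R^2,\Omega)$ of all diffeomorphisms preserving $\Omega$ has an element of order two.
\end{corollary}

We do not determine the isomorphism type of $G/[G,G]$. In particular, we do not know whether it is divisible or has odd torsion. Surfaces of positive genus are not treated here.

\subsection{Outline of the proofs}\label{sec:outline}

Let $P=\{p_1,\dots,p_k\}\subset S^2$ with $k\geq4$. Let $\Gamma_k$ be the group of isotopy classes of orientation-preserving homeomorphisms of $S^2$ which preserve the set $P$. A \emph{half twist} is the element of $\Gamma_k$ which exchanges two points of $P$ by a half turn along an embedded arc avoiding the other points. All half twists are conjugate, and they generate $\Gamma_k$. Let $\nu(g)$ be the least number of half twists and inverse half twists whose product is $g$.

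Fix a closed disc $D$ which contains $p_1,p_2,p_3$ in its interior and contains no other point of $P$. Fix an embedded path in the interior of $D$ from $p_1$ through $p_2$ to $p_3$, and let $\sigma_1,\sigma_2$ be the half twists along its two arcs. The elements
\[
T_V=\sigma_1^2,\qquad T_H=\sigma_2^{-2}
\]
are Dehn twists along two annuli which cross each other twice. They are the mapping classes of the two shears of an eggbeater. Let $F=\langle a,b\rangle$ be the free group of rank two, and define a homomorphism
\begin{equation}\label{eq:kappa}
\kappa:F\to\Gamma_k,\qquad a\mapsto T_VT_H^3T_V,\qquad b\mapsto T_HT_V^4T_H .
\end{equation}
The algebraic part of the proof is the following statement.

\begin{lemma}\label{lem:main}
Let $k\geq4$ be even and let $M>0$. There is $w\in F$ such that $w^2$ is a product of two commutators in $F$, and $\nu(\kappa(w))>M$.
\end{lemma}

To use the lemma, we fill most of the sphere with $k$ small discs of equal area, and mark one point on the boundary of each. An eggbeater which stirs three of these discs is supported in a disc of area about $3/k$. Floer homology shows that if its mapping class has large $\nu$, then all Hamiltonian diffeomorphisms $C^0$-close to it have large Hofer norm (Proposition~\ref{prop:energy}). Lemma~\ref{lem:main} then gives eggbeaters $z_j$ which have this property, are supported in disjoint discs shrinking to $p$, and have squares equal to products of two commutators. Commutators with disjoint supports can be performed simultaneously, so the square of $z=\prod_jz_j$ is again a product of two commutators. On the other hand, $z$ has infinite energy.

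Lemma~\ref{lem:main} is proved in Section~\ref{sec:lemma}, and the theorems in Section~\ref{sec:theorems}.

\subsection{Attribution}

The Floer theory we use was constructed in~\cite{CHMSS1}. The observation that Hofer's norm bounds the number of intersections of some continuation strip with the diagonal is the Strip Lemma of Polterovich and Shelukhin~\cite{PS26}. They also deduced from it the comparison of braids by half twists. They work with four discs. We need arbitrarily many, so we repeat their arguments in Claims~\ref{cl:strip} and~\ref{cl:meridian}.

The existence, in a free group, of elements of large commutator length whose squares have bounded commutator length goes back to Kharlampovich and Myasnikov~\cite{KM01}. The map in Claim~\ref{cl:read} is a non-commutative version of Brooks' counting quasimorphisms~\cite{Br}, and the map in Claim~\ref{cl:transfer} is modelled on the classical transfer. Homeomorphisms of infinite energy which are smooth away from one point appear already in~\cite{CHS1}.

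\section{Proof of the lemma}\label{sec:lemma}

We will compare $\Gamma_k$ with $F$ through maps which are homomorphisms only up to bounded error. The error is measured as follows.

\begin{definition}
Let $K$ be a group with a fixed finite symmetric generating set. For $g\in K$, let $|g|$ be the least $n$ such that $g$ is a product of $n$ elements, each of which is a commutator or a conjugate of a generator. Put $d(g,h)=|g^{-1}h|$.

A map $f:K\to K'$ between two such groups is a \emph{coarse homomorphism} if there is a constant $C_0$ with $d(f(gh),f(g)f(h))\leq C_0$ for all $g,h\in K$.
\end{definition}

The metric $d$ is bi-invariant, and $d(gh,hg)\leq1$. For $F$ we use the generators $a^{\pm1},b^{\pm1}$. For $\Gamma_k$ we use finitely many half twists and their inverses, so that $|g|\leq\nu(g)$.

\begin{claim}\label{cl:lip}
If $f$ is a coarse homomorphism, there is $C$ such that $|f(g)|\leq C(|g|+1)$ for all $g$.
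\end{claim}

\begin{proof}
Taking $g=h=1$ gives $|f(1)|\leq C_0$. Taking $h=g^{-1}$ then gives $d(f(g^{-1}),f(g)^{-1})\leq2C_0$. It follows that $f([g,h])$ is within $7C_0$ of $[f(g),f(h)]$, and that $f(geg^{-1})$ is within $4C_0$ of $f(g)f(e)f(g)^{-1}$. Hence $|f|$ is bounded, say by $C_1$, on commutators and on conjugates of generators. On a product of $n\geq1$ such elements it is at most $n(C_0+C_1)$.
\end{proof}

The words $w$ are provided by the following part of the solution of Tarski's problem, due to Sela~\cite{Se} and to Kharlampovich and Myasnikov~\cite{KM06}.

\begin{theorem*}
The fundamental group of a closed connected surface, orientable or not, of Euler characteristic at most $-2$ satisfies the same first-order sentences as $F$.
\end{theorem*}

\begin{claim}\label{cl:words}
For every $M\in\N$ there is $w\in[F,F]$ such that $w^2$ is a product of two commutators and $|w|>M$.
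\end{claim}

\begin{proof}
Consider the first-order sentence
\[
\forall z,x_1,y_1,x_2,y_2\ \Big(z^2=[x_1,y_1][x_2,y_2]\ \Longrightarrow\ \exists u_1,v_1,\dots,u_{2M},v_{2M}:\ z=\prod_{i=1}^{2M}[u_i,v_i]\Big).
\]
The group $\langle z,x_1,y_1,x_2,y_2\mid z^2=[x_1,y_1][x_2,y_2]\rangle$ is the fundamental group of the closed non-orientable surface of Euler characteristic $-3$. The sentence is false in this group, because $z$ has order two in its abelianization. So the sentence is false in $F$. We obtain $w\in F$ such that $w^2$ is a product of two commutators and $w$ is not a product of $2M$ commutators. Since $F/[F,F]$ is torsion-free, $w\in[F,F]$.

Suppose $|w|\leq M$. Write each conjugate of a generator as $geg^{-1}=[g,e]e$, and move all the letters $e$ to the right. Then $w$ is a product of at most $M$ commutators and of a word $v\in[F,F]$ of length at most $M$. If $v$ is not empty, it has the form $ev_1e^{-1}v_2=[e,v_1]v_1v_2$ for some letter $e$. By induction on the length, $v$ is a product of at most $M$ commutators. This contradicts the choice of $w$.
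\end{proof}

Next let
\[
W=\langle s,t\mid s^2=t^3=1\rangle\cong PSL_2(\Z),\qquad \rho=st,\qquad \lambda=st^{-1},
\]
and define a homomorphism
\[
\iota:F\to W,\qquad a\mapsto\rho^2\lambda^6\rho^2,\qquad b\mapsto\lambda^2\rho^8\lambda^2 .
\]
The exponents are chosen so that a word can be read off from its image.

\begin{claim}\label{cl:read}
There is a coarse homomorphism $r:W\to F$ with $r\circ\iota=\mathrm{id}$.
\end{claim}

\begin{proof}
Every $g\in W$ has a unique reduced expression, in which the letter $s$ alternates with the letters $t^{\pm1}$. Let $\tau(g)$ be the sequence of signs of the exponents of $t$ in this expression. We label four patterns of signs by letters of $F$:
\[
(+,-^6,+)\mapsto a,\qquad(-,+^6,-)\mapsto a^{-1},\qquad(-,+^8,-)\mapsto b,\qquad(+,-^8,+)\mapsto b^{-1}.
\]
Here $-^6$ stands for six consecutive minus signs, and so on. No pattern contains another. Hence distinct occurrences of patterns in a sequence begin at distinct places, and their order by beginning is the same as their order by end. Let $r(g)$ be the product, in this order, of the labels of all occurrences in $\tau(g)$.

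The sequence $\tau(g^{-1})$ is obtained from $\tau(g)$ by reversing the order and changing all signs. Therefore $r(g^{-1})=r(g)^{-1}$. Suppose now that $g_1eg_2$ is a reduced expression, where $e$ is empty or a single letter. The occurrences which lie neither in $\tau(g_1)$ nor in $\tau(g_2)$ begin at no more than ten places. So
\begin{equation}\label{eq:concat}
r(g_1eg_2)=r(g_1)\,v\,r(g_2),\qquad\text{with $v$ a word of length at most }10 .
\end{equation}

Given $g,h\in W$, there are reduced expressions
\[
g=g_1\,e\,c,\qquad h=c^{-1}e'\,h_1,\qquad gh=g_1\,e''\,h_1,
\]
where $c$ is the part that cancels, and $e,e',e''$ are empty or single letters. By~\eqref{eq:concat},
\[
r(g)r(h)=r(g_1)\,v_1v_2\,r(h_1),\qquad r(gh)=r(g_1)\,v_3\,r(h_1),
\]
with each $v_i$ of length at most $10$. Thus $d(r(gh),r(g)r(h))\leq30$.

It remains to compute $r\circ\iota$. The sign sequences of $\iota(a),\iota(a)^{-1},\iota(b),\iota(b)^{-1}$ are, respectively,
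\[
(+,+,-^6,+,+),\quad(-,-,+^6,-,-),\quad(-,-,+^8,-,-),\quad(+,+,-^8,+,+).
\]
Take a reduced word $w\in F$ and concatenate the images of its letters. No reduction occurs between two positive letters, or between two negative letters. The remaining junctions are
\[
ab^{-1}:\ t\cdot t,\qquad ba^{-1}:\ t^{-1}\cdot t^{-1},\qquad a^{-1}b:\ t^{-1}s\cdot st^{-1},\qquad b^{-1}a:\ ts\cdot st .
\]
In each of them the two outermost signs merge into one, and the reduction stops. So every run of six or eight signs survives, together with its two neighbours. At most four signs lie between two consecutive such runs, so no other pattern occurs. Hence $r(\iota(w))=w$.
\end{proof}

The last claim passes from $k$ marked points to four, by forgetting points in all possible ways.

\begin{claim}\label{cl:transfer}
There is a coarse homomorphism $\tr:\Gamma_k\to W$ such that $\tr(\kappa(w))=\iota(w)^{k-3}$ for all $w\in[F,F]$.
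\end{claim}

\begin{proof}
Let $A_0=\{p_1,p_2,p_3,p_4\}$, and extend the path through $p_1,p_2,p_3$ to $p_4$. The mapping class group $\Gamma_4$ of $(S^2,A_0)$ is generated by the half twists $\sigma_1,\sigma_2,\sigma_3$ along this path. Its defining relations are the braid relations together with
\[
\sigma_1\sigma_2\sigma_3^2\sigma_2\sigma_1=1,\qquad(\sigma_1\sigma_2\sigma_3)^4=1
\]
(see~\cite[Theorem 4.5]{Bir}). In $W$ we have $\rho\lambda^{-1}\rho=\lambda^{-1}\rho\lambda^{-1}=s$. Hence
\[
\pi:\Gamma_4\to W,\qquad\sigma_1,\sigma_3\mapsto\rho,\qquad\sigma_2\mapsto\lambda^{-1}
\]
is a homomorphism. It sends $T_V$ to $\rho^2$ and $T_H$ to $\lambda^2$.

For each four-element subset $A\subset P$, choose an orientation-preserving homeomorphism $h_A$ of $S^2$ with $h_A(A)=A_0$. If $A$ contains $p_1,p_2,p_3$, choose $h_A$ to be the identity on $D$. For $g\in\Gamma_k$ put
\[
\alpha(g,A)=\pi\big(h_{g(A)}\,g\,h_A^{-1}\big),\qquad\tr(g)=\prod_A\alpha(g,A),
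\]
where the product is taken over all $N=\binom k4$ subsets, in a fixed order. We have $\alpha(gg',A)=\alpha(g,g'(A))\,\alpha(g',A)$. Therefore $\tr(gg')$ and $\tr(g)\tr(g')$ are products of the same $2N$ factors, in different orders. Exchanging two adjacent factors moves a product by a distance of at most $1$. So $\tr$ is a coarse homomorphism.

The twists $T_V,T_H$ fix $P$ pointwise, so $g\mapsto\alpha(g,A)$ is a homomorphism on the group they generate. Suppose that $A$ omits one of $p_1,p_2,p_3$. Then at least one of the two twists is along a curve bounding a disc with at most one point of $A$, and so it is trivial relative to $A$. The homomorphism then has cyclic image, and $\alpha(\kappa(w),A)=1$ for $w\in[F,F]$.

There are exactly $k-3$ subsets $A$ containing $p_1,p_2,p_3$. For these, $h_A$ commutes with every homeomorphism supported in $D$. Comparing~\eqref{eq:kappa} with the definition of $\iota$ gives $\alpha(\kappa(w),A)=\iota(w)$.
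\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $w\in[F,F]$ be such that $w^2$ is a product of two commutators. Since $k$ is even,
\[
\tr(\kappa(w))=\iota(w)^{k-3}=\iota(w)\cdot\iota(w^2)^{(k-4)/2},
\]
and the last factor is a product of $k-4$ commutators. Hence $|\iota(w)|\leq|\tr(\kappa(w))|+k-4$. Apply Claim~\ref{cl:lip} to $r$ and to $\tr$. We get a constant $C_k$, independent of $w$, such that
\[
|w|=|r(\iota(w))|\leq C_k\big(|\kappa(w)|+1\big)\leq C_k\big(\nu(\kappa(w))+1\big).
\]
By Claim~\ref{cl:words}, the left-hand side can be made arbitrarily large.
\end{proof}

\section{Proof of the theorems}\label{sec:theorems}

Throughout this section $S^2$ has area $1$. The dependencies between the statements are as follows.
\begin{center}
\begin{tikzcd}[column sep=small]
\text{Claims \ref{cl:lip}--\ref{cl:transfer}}\arrow[d] & & \text{Claims \ref{cl:strip}--\ref{cl:chords}}\arrow[d]\\
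\text{Lemma \ref{lem:main}}\arrow[r] & \text{Proposition \ref{prop:product}}\arrow[d] & \text{Proposition \ref{prop:energy}}\arrow[l]\\
& \text{Theorems \ref{thm:root}, \ref{thm:torsion}} &
\end{tikzcd}
\end{center}

\subsection{Additional definitions}

Let $k\geq4$. A \emph{packing} is a collection of $k$ disjoint smooth closed discs $B_1,\dots,B_k\subset S^2$, each of area
\[
q=\frac{1}{k+\frac12}.
\]
Put $L_i=\partial B_i$ and $L=\bigcup_iL_i$, and mark points $p_i\in L_i$. The complement of the discs has area $q/2$ and $k$ boundary circles. So with
\[
\eta=\frac{q}{4(k-1)}>0
\]
we have $q/2+2\eta(k-1)=q$. This says that $L$ is an $\eta$-monotone link in the sense of~\cite{CHMSS1}.

Let $X=\Sym^k(S^2)$, and let $\Delta\subset X$ be the complex hypersurface of configurations with a repeated point. Let $\T\subset X\setminus\Delta$ be the torus of configurations with one point on each $L_i$. The set $P=\{p_1,\dots,p_k\}$ is a point of $\T$.

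\begin{definition}
A \emph{chord} of a Hamiltonian $H$ on $S^2$ is a path
\[
x(t)=\{\phi_H^t(x_1),\dots,\phi_H^t(x_k)\},\qquad t\in[0,1],
\]
with $x(0),x(1)\in\T$. We call $H$ \emph{non-degenerate} if $\phi_H^1(L)$ is transverse to $L$.
\end{definition}

Chords avoid $\Delta$. The map $\pi_1(\T,P)\to\pi_1(X\setminus\Delta,P)$ is trivial, since the circle $L_i$ contracts in $B_i$ without meeting the other marked points. So closing a chord $x$ by paths in $\T$ gives a well-defined element of $\pi_1(X\setminus\Delta,P)$. Extend this loop of configurations to an isotopy of $S^2$ starting at the identity. The class of the final homeomorphism is denoted $\mu(x)\in\Gamma_k$. The passage from loops to mapping classes respects products, up to their order, and sends a meridian of the smooth part of $\Delta$ to a half twist or its inverse (see~\cite[Chapter 9]{FM}).

\subsection{Review of link Floer homology}\label{sec:review}

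We recall what we need from~\cite[\S6]{CHMSS1}, where the theory is constructed for monotone links with any number of components. We follow the sign conventions of~\cite[\S3]{PS26}.

Let $H_0,H_1$ be non-degenerate. One equips $X$ with a symplectic form $\omega_X$ which agrees with the form induced by $\omega$ outside a small neighbourhood of $\Delta$. One replaces $H_i$ by the smooth Hamiltonian
\[
K_{i,t}(\{x_1,\dots,x_k\})=\chi\sum_{l=1}^kH_{i,t}(x_l)+(1-\chi)\,k\int_{S^2}H_{i,t}\,\omega .
\]
Here $\chi:X\to[0,1]$ vanishes on that neighbourhood, and equals $1$ near all trajectories of $H_0$ and $H_1$ which start on $\T$. This does not change the chords, and
\begin{equation}\label{eq:K}
k\min(H_{0,t}-H_{1,t})\leq K_{0,t}-K_{1,t}\leq k\max(H_{0,t}-H_{1,t}).
\end{equation}
A cap $\hat x$ of a chord $x$ is a homotopy from the constant path at $P$ to $x$, through paths with ends on $\T$. Its action is
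\[
\A_i(\hat x)=\int_0^1K_{i,t}(x(t))\,dt-\int\hat x^*\omega_X-\eta\,(\hat x\cdot\Delta).
\]
We use the following two facts.

\begin{enumerate}
\item[(F1)] The capped chords of $H_i$ generate a complex $CF(H_i)$, of finite dimension over a field of Laurent series. Its homology is non-zero. The \emph{level} of a chain is the largest action of its terms. For a non-zero homology class $\alpha$, the infimum $c(\alpha)$ of the levels of its representatives is finite.

\item[(F2)] There are continuation maps $CF(H_1)\to CF(H_0)$ and $CF(H_0)\to CF(H_1)$, which are mutually inverse on homology. They count solutions $u:\R\times[0,1]\to X$ of the Floer equation for an interpolation $K^s$ between $K_1$ and $K_0$, with boundary on $\T$. These \emph{continuation strips} are holomorphic near $\Delta$. The interpolation can be taken arbitrarily close to a monotone linear one.
\end{enumerate}

Suppose that a continuation strip $u$ goes from a capped chord $\hat x_1$ of $H_1$ to a capped chord $\hat x_0$ of $H_0$. The usual energy identity reads
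\[
\A_0(\hat x_0)-\A_1(\hat x_1)=-E(u)+\int_{\R\times[0,1]}(\partial_sK^s_t)(u)\,ds\,dt-\eta\,(u\cdot\Delta),
\]
where $E(u)\geq0$ is the energy. Also $u\cdot\Delta\geq0$, by positivity of intersections. By~\eqref{eq:K}, for any given $\delta>0$ the interpolation can be chosen so that
\begin{equation}\label{eq:action}
\A_0(\hat x_0)\leq\A_1(\hat x_1)+k\int_0^1\max(H_{0,t}-H_{1,t})\,dt+\delta-\eta\,(u\cdot\Delta).
\end{equation}
The same holds with the roles of $H_0$ and $H_1$ exchanged.

\subsection{The energy estimate}

\begin{prop}\label{prop:energy}
Let $y\in G(S^2)$ fix $L$ pointwise, and let $[y]\in\Gamma_k$ be its mapping class. Suppose that $y$ is the uniform limit of a sequence $\psi_n\in\Ham(S^2)$ with $\|\psi_n\|\leq E$. Then
\[
\nu([y])\leq kE/\eta .
\]
\end{prop}

The proposition follows from three claims, whose proofs are given afterwards.

\begin{claim}\label{cl:strip}
Let $H_0,H_1$ be non-degenerate and let $\delta>0$. There is a continuation strip $u$ from a chord of $H_1$ to a chord of $H_0$ such that $\eta\,(u\cdot\Delta)\leq k\|H_0-H_1\|+3\delta$.
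\end{claim}

\begin{claim}\label{cl:meridian}
If $u$ is a continuation strip from $x_1$ to $x_0$, then $\nu\big(\mu(x_0)^{-1}\mu(x_1)\big)\leq u\cdot\Delta$.
\end{claim}

\begin{claim}\label{cl:chords}
Let $y\in G(S^2)$ fix $L$ pointwise. There is a $C^0$-open neighbourhood $\mathcal U(y)$ of $y$ such that, whenever $\phi_H^1\in\mathcal U(y)$, every chord $x$ of $H$ satisfies $\mu(x)=[y]$.
\end{claim}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Let $\delta>0$, and take $n$ with $\psi_n\in\mathcal U(y)$. By slightly perturbing a Hamiltonian which generates $\psi_n$, we find a non-degenerate $H_1$ with $\|H_1\|\leq E+\delta$ and $\phi^1_{H_1}\in\mathcal U(y)$. By slightly perturbing the zero Hamiltonian, we find a non-degenerate $H_0$ with $\|H_0\|\leq\delta$ and $\phi^1_{H_0}\in\mathcal U(\mathrm{id})$.

Let $u$ be the strip given by Claim~\ref{cl:strip}, from $x_1$ to $x_0$. By Claim~\ref{cl:chords}, $\mu(x_1)=[y]$ and $\mu(x_0)=1$. By Claim~\ref{cl:meridian},
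\[
\eta\,\nu([y])\leq\eta\,(u\cdot\Delta)\leq k(E+2\delta)+3\delta .
\]
Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:strip}]
Put
\[
m_+=k\int_0^1\max(H_{0,t}-H_{1,t})\,dt,\qquad m_-=k\int_0^1\min(H_{0,t}-H_{1,t})\,dt .
\]
By (F1) there is a non-zero homology class $\alpha_1$ of $CF(H_1)$. Let $\alpha_0$ be its image under continuation. By~\eqref{eq:action}, the continuation map in the opposite direction raises levels by at most $-m_-+\delta$. So
\[
c(\alpha_1)\leq c(\alpha_0)-m_-+\delta .
\]
Choose a cycle $\xi$ representing $\alpha_1$, of level at most $c(\alpha_1)+\delta$. Its image represents $\alpha_0$, so the image has a term $\hat x_0$ with $\A_0(\hat x_0)\geq c(\alpha_0)$. This term is produced by some strip $u$ which starts at a term $\hat x_1$ of $\xi$. By~\eqref{eq:action},
\[
\eta\,(u\cdot\Delta)\leq m_++\delta+\A_1(\hat x_1)-\A_0(\hat x_0)\leq m_++2\delta+c(\alpha_1)-c(\alpha_0)\leq m_+-m_-+3\delta .
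\]
Finally, $m_+-m_-=k\|H_0-H_1\|$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:meridian}]
The strip avoids $\Delta$ near its boundary and near its ends, and it is holomorphic near $\Delta$. Hence it meets $\Delta$ in finitely many points, each with positive multiplicity. After a small perturbation near these points, it meets the smooth part of $\Delta$ transversally in exactly $u\cdot\Delta$ points. The boundary loop of the strip is therefore a product of $u\cdot\Delta$ conjugates of meridians in $X\setminus\Delta$. This loop consists of $x_0$, of $x_1$ traversed backwards, and of two paths in $\T$. Passing to mapping classes, and using that $\nu$ is invariant under conjugation and inversion, gives the claim.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:chords}]
Identify each $L_i$ with $\R/\Z$. Using vector fields supported in disjoint collars of the circles, choose a continuous family $g_\theta$, $\theta\in\R^k$, of diffeomorphisms of $S^2$, such that $g_0=\mathrm{id}$ and $g_\theta$ rotates $L_i$ by $\theta_i$.

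The homeomorphisms $y_\theta=g_\theta^{-1}yg_\theta$ fix $P$ and depend continuously on $\theta$. So they all have mapping class $[y]$. The mapping class of a homeomorphism preserving $P$ is locally constant in the $C^0$ topology, and the family $\{y_\theta:\theta\in[0,1]^k\}$ is compact. Hence there is $\epsilon>0$ such that every homeomorphism which preserves $P$ and is $\epsilon$-close to a member of this family has class $[y]$.

Let $\psi=\phi_H^1$ be $C^0$-close to $y$, and let $x$ be a chord of $H$. Write $x(0)=g_\theta(P)$ with $\theta\in[0,1]^k$. Since $y$ fixes $L$ pointwise, $\psi$ moves the points of $x(0)$ only slightly. Since $x(1)\in\T$, we get $x(1)=g_{\theta'}(P)$ with $\theta'$ close to $\theta$. Close the chord by the paths $g_{s\theta}(P)$ and $g_{(1-s)\theta'}(P)$, $s\in[0,1]$. The resulting loop is covered by the concatenation of the three isotopies
\[
g_{s\theta},\qquad\phi_H^s\,g_\theta,\qquad g_{(1-s)\theta'}\,g_{\theta'}^{-1}\,\psi\,g_\theta .
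\]
So $\mu(x)$ is the class of $g_{\theta'}^{-1}\psi g_\theta$. As $\psi$ tends to $y$, the distance from this homeomorphism to $y_\theta$ tends to zero, uniformly over all chords. Once it is less than $\epsilon$, we have $\mu(x)=[y]$.
\end{proof}

\subsection{The construction}

Fill in the boundary circles of $\Sigma$ by discs and rescale the area form. We may thus regard $\Sigma$ as a subset of the sphere of area $1$. Extending homeomorphisms by the identity and Hamiltonians by zero gives
\begin{equation}\label{eq:extend}
G(\Sigma)\subset G(S^2),\qquad\FHomeo(\Sigma)\subset\FHomeo(S^2).
\end{equation}
From now on, Hofer norms are taken in $\Ham(S^2)$.

Let $U_1$ be a closed disc around $p$, contained in the interior of $\Sigma$ and in the prescribed neighbourhood of $p$. Suppose that a closed disc $U_j$ around $p$ has been constructed, together with $z_1,\dots,z_{j-1}\in\Ham(\Sigma)$. We construct $z_j$ and $U_{j+1}$ in three steps.

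\medskip\noindent\emph{The packing.}
Choose an even number $k=k_j\geq4$ so large that the interior of $U_j\setminus\{p\}$ contains a smooth closed disc $D_j$ of area $13q/4$, where $q=1/(k+\frac12)$. Place three disjoint discs $B_1,B_2,B_3$ of area $q$ in the interior of $D_j$. The complement of $D_j$ is an open disc of area $(k-3)q+q/4$. Place in it disjoint discs $B_4,\dots,B_k$ of area $q$, with $p$ in the interior of $B_k$. This is a packing. Denote its link by $L^{(j)}$ and its constant $\eta$ by $\eta_j$.

Let $U_{j+1}$ be a closed disc around $p$, of diameter less than $1/j$, contained in the interior of $U_j\cap B_k$. Note that $U_{j+1}$ is disjoint from $D_j$.

\medskip\noindent\emph{The shears.}
In the interior of $D_j$, join $B_1$ to $B_2$ and $B_2$ to $B_3$ by disjoint arcs $\gamma_1,\gamma_2$ which meet the discs only at their endpoints. We use the notation of Subsection~\ref{sec:outline}, with $D=D_j$ and with a path from $p_1$ through $p_2$ to $p_3$ inside $B_1\cup\gamma_1\cup B_2\cup\gamma_2\cup B_3$. Let $\kappa_j$ be the corresponding homomorphism~\eqref{eq:kappa}.

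Let $C_V$ and $C_H$ be thin annuli in the interior of $D_j$, disjoint from the packing, along the boundaries of regular neighbourhoods of $B_1\cup\gamma_1\cup B_2$ and of $B_2\cup\gamma_2\cup B_3$. Each of them can be identified with $[0,\ell]\times\R/\Z$, for some $\ell>0$, so that the area form is $dx\wedge d\vartheta$. Consider the shear
\[
(x,\vartheta)\mapsto(x,\vartheta\pm u(x)),
\]
where $u$ is smooth, equal to $0$ near $0$ and equal to $1$ near $\ell$. It extends by the identity to an area-preserving diffeomorphism supported in the interior of $D_j$. Every such diffeomorphism is generated by a Hamiltonian supported in $D_j$. With the appropriate signs we obtain $f_V,f_H\in\Ham(\Sigma)$, which fix $L^{(j)}$ pointwise and have mapping classes $T_V,T_H$. Define a homomorphism
\[
\Phi_j:F\to\Ham(\Sigma),\qquad a\mapsto f_Vf_H^3f_V,\qquad b\mapsto f_Hf_V^4f_H .
\]
For every $w\in F$, the eggbeater map $\Phi_j(w)$ is supported in $D_j$, fixes $L^{(j)}$ pointwise, and has mapping class $\kappa_j(w)$.

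\medskip\noindent\emph{The word.}
Put $e_j=\sum_{i<j}\|z_i\|$. By Lemma~\ref{lem:main}, there are $w_j,a_j,b_j,a'_j,b'_j\in F$ such that
\begin{equation}\label{eq:choice}
w_j^2=[a_j,b_j][a_j',b_j'],\qquad\nu(\kappa_j(w_j))>\frac{k_j(j+e_j)}{\eta_j}.
\end{equation}
Set $z_j=\Phi_j(w_j)$. This completes the inductive step.

\medskip
The discs $D_j$ are pairwise disjoint and converge to $p$. So for any $A\subset\N$ and any words $v_j\in F$, the partial products of $\prod_{j\in A}\Phi_j(v_j)$ converge uniformly to an element of $G(\Sigma)$. This element is supported in $U_1$ and is smooth away from $p$. Put
\[
z_A=\prod_{j\in A}z_j .
\]

\begin{prop}\label{prop:product}
For every $A\subset\N$, the element $z_A^2$ is a product of two commutators of elements of $G(\Sigma)$ which are supported in $U_1$ and smooth away from $p$. If $A$ is finite, then $z_A\in[G(\Sigma),G(\Sigma)]$. If $A$ is infinite, then $z_A\notin\FHomeo(S^2)$.
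\end{prop}

\begin{proof}
Since the supports are disjoint, the first part of~\eqref{eq:choice} gives
\[
z_A^2=\Big[\prod_{j\in A}\Phi_j(a_j),\prod_{j\in A}\Phi_j(b_j)\Big]\,\Big[\prod_{j\in A}\Phi_j(a'_j),\prod_{j\in A}\Phi_j(b'_j)\Big].
\]
It also shows that $w_j\in[F,F]$, because $F/[F,F]$ is torsion-free. This proves the statement about finite $A$.

Let $A$ be infinite, and suppose that $z_A$ is the uniform limit of $\psi_n\in\Ham(S^2)$ with $\|\psi_n\|\leq E$. Choose $j\in A$ with $j>E$, and put
\[
\theta=\prod_{i\in A,\ i<j}z_i,\qquad y=\theta^{-1}z_A=z_j\prod_{i\in A,\ i>j}z_i .
\]
Then $y$ is the uniform limit of the Hamiltonian diffeomorphisms $\theta^{-1}\psi_n$, whose Hofer norms are at most $E+e_j$.

The product over $i>j$ is supported in $U_{j+1}$, which lies in the interior of one disc of the $j$-th packing. By the Alexander trick, this product is isotopic to the identity relative to $L^{(j)}$. Thus $y$ fixes $L^{(j)}$ pointwise, and $[y]=\kappa_j(w_j)$. Proposition~\ref{prop:energy} gives
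\[
\nu(\kappa_j(w_j))\leq\frac{k_j(E+e_j)}{\eta_j},
\]
which contradicts~\eqref{eq:choice}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:root},~\ref{thm:torsion} and Corollary~\ref{cor:plane}}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
Take $z=z_\N$, and apply Proposition~\ref{prop:product} and~\eqref{eq:extend}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
The subsets of $\N$ form a $\Z/2$-vector space under the symmetric difference $\triangle$. Its quotient $\mathcal V$ by the subspace of finite sets has dimension $2^{\aleph_0}$. We have
\[
z_Az_{A'}=z_{A\triangle A'}\,z_{A\cap A'}^2 .
\]
So, by Proposition~\ref{prop:product}, the map $A\mapsto z_A$ induces a homomorphism $\mathcal V\to G/[G,G]$. By~\eqref{eq:incl} we can compose it with the quotient maps
\[
G/[G,G]\to G/\Hameo(\Sigma)\to G/\FHomeo(\Sigma).
\]
The composition is injective, by the last statement of Proposition~\ref{prop:product} and by~\eqref{eq:extend}. Hence $\mathcal V$ embeds into all three groups.
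\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
By the theorem of Greene and Shiohama~\cite{GS}, after rescaling $\Omega$ we may identify $(\R^2,\Omega)$ with $S^2\setminus\{p\}$. Extension over $p$ then defines a homomorphism $\Diff(\R^2,\Omega)\to G(S^2)$. The five homeomorphisms of Theorem~\ref{thm:root} fix $p$ and restrict to elements of $\Diff(\R^2,\Omega)$. So the class of $z$ in the abelianization of $\Diff(\R^2,\Omega)$ has trivial square. The class itself is non-trivial, since its image in the abelian group $G(S^2)/\FHomeo(S^2)$ is non-trivial.
\end{proof}

\end{document}
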